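\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{The greatest prime factor of shifted factorials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The \emph{greatest prime factor} of an integer $m$ is written $P(m)$, with the convention that $P(m)=1$ when $m\in\{-1,0,1\}$.

No prime $p\le n$ divides $n!+1$, so $P(n!+1)>n$. This paper deals with the question whether the ratio $P(n!+1)/n$ is unbounded. The question has been open since the work of Erd\H{o}s and Stewart \cite{ES} in 1976.

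The unconditional bounds that hold for every $n$ are close to the trivial one. It is shown in \cite{ES} that
$$P(n!+1)>n+(1-o(1))\frac{\log n}{\log\log n}.$$
Assuming the $abc$ conjecture, Murty and Wong \cite{MW} proved that $P(n!+1)>(1+o(1))\,n\log n$. Much more is known for the sequence $2^n-1$. Stewart \cite{St13} proved that $P(2^n-1)/n$ tends to infinity, and the lower bound $n^{3/2-\varepsilon}$ has recently been obtained for almost all $n$ (\cite{Pre}).

\medskip

Our main result is as follows.

\begin{theo}\label{theo:main}
Let $A\ge 1$ be an integer and let $(a_n)$ be a sequence of integers such that $0<|a_n|\le n^A$ for all large $n$. For every real number $c>0$, the set of integers $n\ge 3$ such that
$$P(n!+a_n)\le c\,\frac{n\log n}{\log\log n}$$
has upper density at most $3000(A+1)c$. In particular, if $\psi(n)\to+\infty$, then
$$P(n!+a_n)>\frac{n\log n}{\psi(n)\log\log n}$$
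for all $n$ outside a set of density zero, and
$$\limsup_{n\to\infty}\frac{P(n!+1)}{n}=+\infty .$$
\end{theo}

Erd\H{o}s and Stewart \cite{ES} proved that this upper limit exceeds $2$. Luca and Shparlinski \cite{LS} obtained the lower bound $5/2$, for $n!+f(n)$ with $f$ any non-zero polynomial in $\bZ[X]$. Stewart \cite{St04} reached $11/2$ for $n!+1$. The best earlier bound known to us is $1+9\log 2=7.238\ldots$, proved by Lai \cite{Lai} for every such $f$. Theorem \ref{theo:main} applies to all these sequences. On a set of lower density as close to $1$ as we please, it comes within a factor $O(\log\log n)$ of the bound that follows from the $abc$ conjecture. We do not prove that $P(n!+1)/n$ tends to infinity along all the integers.

As in the papers just quoted, one has to show that a single prime cannot divide many terms of the sequence to a high power. Take $a_n=1$, and let $Q$ divide $n!+1$ for $j$ values of $n$ between $x$ and $2x$. Two neighbouring values $n<n'$ give a product $(n+1)\cdots n'$ of about $x/j$ consecutive integers which is congruent to $1$ modulo $Q$. Hence $\log Q\ll (x/j)\log x$. Stewart and Lai improve the constant by comparing two such products of nearly equal length. We use about $\log x$ of them at once. Near each product, the polynomial $(t+1)\cdots(t+M)$, for a suitable $M$, takes values that are congruent modulo $Q$ to small integers. From these values we build an interpolation determinant which is divisible by $Q^M$, and we use Rolle's theorem to see that it can be chosen non-zero. This replaces $\log x$ by $\log\log x$ in the bound for $\log Q$.

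\medskip

The argument also gives the next statement, in which $v_p$ is the $p$-adic valuation.

\begin{theo}\label{theo:valuations}
Let $A$ and $(a_n)$ be as in Theorem \ref{theo:main}. There is a real number $x_0$ such that, for every $x\ge x_0$ and every prime $p$,
$$\sum_{x<n\le 2x}v_p(n!+a_n)\log p\le 240(A+1)\,x\log x\,\log\log x .$$
\end{theo}

\section{Notation and background}

\subsection{}
The integer $A$ and the sequence $(a_n)$ are fixed from now on, and we put $u_n=n!+a_n$. The letter $x$ denotes a real number which is always assumed to be large enough in terms of $A$ and $(a_n)$. By Stirling's formula, every integer $n\in(x,2x]$ then satisfies $u_n>0$ and
\begin{equation}\label{eq:size}
0<|a_n|\le (2x)^A,\qquad \tfrac12\,x\log x\le \log u_n\le 3x\log x .
\end{equation}

\begin{defi}
A \emph{block} is a pair of integers $(n,n')$ with $x<n<n'\le 2x$. Its \emph{length} is $g=n'-n$ and its \emph{product} is $U=n'!/n!$.
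\end{defi}

\begin{rema}\label{rema:block}
The product of a block satisfies $x^g<U\le (2x)^g$. Moreover
$$Uu_n-u_{n'}=a_nU-a_{n'},$$
so every common divisor of $u_n$ and $u_{n'}$ divides $a_nU-a_{n'}$.
\end{rema}

\subsection{Binomial coefficients}
Let $t_0\in\bZ$ and let $N\ge1$ be an integer. A polynomial in $t$ of degree $<N$ which takes integer values on $\bZ$ is a linear combination, with integer coefficients, of the polynomials $\binom{t-t_0}{\alpha}$ for $0\le \alpha<N$.

Let $H\ge N$ be an integer. For all integers $b$ and $m$ with $0\le b\le H$ and $0\le m\le N$, we have
\begin{equation}\label{eq:binom}
\binom{b}{m}\le\binom{H}{m}\le \Big(\frac HN\Big)^{N}\sum_{i=0}^{H}\binom Hi\Big(\frac NH\Big)^{i}\le\Big(\frac{eH}{N}\Big)^{N}.
\end{equation}

\subsection{Prime numbers}
Let $L_m$ be the least common multiple of $1,\ldots,m$, and let $\pi(y)$ be the number of primes $\le y$. We need two estimates of Chebyshev type: $L_m\le 4^m$ for all $m\ge 1$ (see \cite{Ha}), and $\pi(y)\le 2y/\log y$ for all large $y$.

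\section{Some preliminaries}

\subsection{Products of consecutive integers}
The first lemma is the usual estimate attached to a single block.

\begin{lemm}\label{lemm:oneblock}
Let $(n,n')$ be a block of length $g>A$ and let $Q\ge1$ be a common divisor of $u_n$ and $u_{n'}$. Then $\log Q\le 3g\log x$.
\end{lemm}

\begin{proof}
Let $U$ be the product of the block. We have $|a_nU|>x^{A+1}\ge(2x)^A\ge|a_{n'}|$, so the integer $a_nU-a_{n'}$ is not zero. It is a multiple of $Q$ by Remark \ref{rema:block}. Therefore
$$Q\le (2x)^{A+g}+(2x)^A\le (2x)^{2g}\le x^{3g}.\qedhere$$
\end{proof}

The second lemma bounds the common part of two nearby products.

\begin{lemm}\label{lemm:gcd}
Let $M\ge1$ and $H\ge 2M$ be integers. Let $I$ and $J$ be non-empty sets, each made of at most $M$ consecutive positive integers. Assume that $\max I<\min J$ and $\max J-\min I\le H$. Then
$$\gcd\Big(\prod_{\nu\in I}\nu,\ \prod_{\nu\in J}\nu\Big)\le\Big(\frac{30H^2}{M}\Big)^{M}.$$
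\end{lemm}

\begin{proof}
The set $D$ of differences $\nu'-\nu$, with $\nu\in I$ and $\nu'\in J$, consists of $m\le 2M$ consecutive positive integers. Its largest element $b$ is at most $H$.

Fix a prime $p$. Let $\kappa\ge 0$ be the largest integer such that $I$ and $J$ both contain a multiple of $p^\kappa$. One of the two sets contains no multiple of $p^{\kappa+1}$, and it contains at most $\lfloor M/p^s\rfloor+1$ multiples of $p^s$ for $1\le s\le\kappa$. The valuation of the greatest common divisor is therefore at most $v_p(M!)+\kappa$.

On the other hand,
$$v_p\binom bm=\sum_{s\ge1}\Big(\#\{d\in D: p^s\mid d\}-\lfloor m/p^s\rfloor\Big).$$
All the terms of this sum are non-negative. The set $D$ contains a multiple of $p^\kappa$, so the term of index $s$ is at least $1$ when $s\le\kappa$ and $p^s>m$. The number of integers $s\ge1$ with $p^s\le m$ is $v_p(L_m)$. Hence $\kappa\le v_p(L_m)+v_p\binom bm$.

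It follows that the greatest common divisor divides $M!\,L_m\binom bm$. By \eqref{eq:binom}, this integer is at most
$$M^M\,4^{2M}\Big(\frac{eH}{2M}\Big)^{2M}=\Big(\frac{4e^2H^2}{M}\Big)^M,$$
and $4e^2<30$.
\end{proof}

\subsection{A zero estimate}
The next lemma will show that our matrix has maximal rank.

\begin{lemm}\label{lemm:zero}
Let $M$, $k$ and $r$ be positive integers with $k\le M$ and $rk\ge 6M$. Let $T_1,\ldots,T_r$ be pairwise disjoint sets, each made of $k+1$ consecutive positive integers, and let $\rho_1,\ldots,\rho_r$ be pairwise distinct real numbers. Put $W(t)=(t+1)(t+2)\cdots(t+M)$. Let $V,B\in\bR[t]$ satisfy $\deg V<2M$, $\deg B<M$ and
$$V(t)=\rho_i\,W(t)B(t)\qquad\text{for }1\le i\le r\text{ and }t\in T_i .$$
Then $V=B=0$.
\end{lemm}

\begin{proof}
Assume that $B\neq0$, and consider the rational function $R=V/(WB)$. There are $rk$ intervals $[t,t+1]$ whose two endpoints lie in the same set $T_i$, and their interiors are disjoint. None of them contains a root of $W$, and at most $2(M-1)$ of them contain a root of $B$. On each of the others, $R$ is differentiable and takes the same value at both endpoints. By Rolle's theorem, the polynomial
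$$V'\,WB-V\,(WB)'$$
has at least $rk-2(M-1)>4M$ distinct roots. Its degree is less than $4M$, so it is zero. Thus $V=\gamma WB$ for some $\gamma\in\bR$.

We now have $(\gamma-\rho_i)B(t)=0$ for all $i$ and all $t\in T_i$. Since $\gamma=\rho_i$ for at most one index $i$, the polynomial $B$ has at least $(r-1)(k+1)\ge rk-k\ge 5M$ roots. This is impossible.

Hence $B=0$. Then $V$ has $r(k+1)>2M$ roots, and $V=0$ as well.
\end{proof}

\section{An interpolation determinant}

The following proposition is the main step of the proof. We use an interpolation determinant in the sense of Laurent \cite{La}, written in a basis of binomial polynomials as in Feldman's work on linear forms in logarithms \cite{Fe}.

\begin{prop}\label{prop:det}
Let $M$, $H$, $k$ and $r$ be positive integers such that
\begin{equation}\label{eq:param}
3k<M\le x,\qquad H\ge 2M,\qquad rk\ge 6M
\end{equation}
and
\begin{equation}\label{eq:separation}
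x^{2k}(2x)^{2A}\Big(\frac{30H^2}{M}\Big)^{M}\le x^{M}.
\end{equation}
Let $(n_1,n_1'),\ldots,(n_r,n_r')$ be blocks such that
\begin{enumerate}
\item[$\bullet$] $n_i'\le n_{i+1}$ for $1\le i<r$,
\item[$\bullet$] $M-2k\le n_i'-n_i\le M-k$ for $1\le i\le r$,
\item[$\bullet$] $n_r'-n_1+k\le H$.
\end{enumerate}
Let $Q\ge 1$ be an integer which divides $u_{n_i}$ and $u_{n_i'}$ for every $i$. Then
$$\log Q\le 6M\log\frac{eH}{2M}+(2k+3A+3)\log(3x).$$
\end{prop}

\begin{proof}
Let $U_i$ be the product of the $i$-th block, and put
$$b_i=a_{n_i},\qquad b_i'=a_{n_i'},\qquad \rho_i=\frac{b_i'}{b_iU_i}.$$
By Remark \ref{rema:block},
\begin{equation}\label{eq:cong}
b_iU_i\equiv b_i'\pmod Q .
\end{equation}

We first check that the numbers $\rho_i$ are pairwise distinct. Suppose that $\rho_i=\rho_l$ with $i<l$. Then $b_i'b_lU_l=b_l'b_iU_i$, so $U_i/\gcd(U_i,U_l)$ divides the non-zero integer $b_i'b_l$. Lemma \ref{lemm:gcd} applies to the sets $\{n_i+1,\ldots,n_i'\}$ and $\{n_l+1,\ldots,n_l'\}$. Together with \eqref{eq:size} and \eqref{eq:separation}, it gives
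$$U_i\le (2x)^{2A}\Big(\frac{30H^2}{M}\Big)^M\le x^{M-2k}.$$
This is false, because the $i$-th block has length at least $M-2k$.

\medskip

Put
$$T_i=\{n_i-k,\ldots,n_i\},\qquad T=T_1\cup\cdots\cup T_r,\qquad t_0=n_1-k .$$
The sets $T_i$ consist of positive integers. They are pairwise disjoint, since
$$n_{i+1}-k\ge n_i'-k\ge n_i+M-3k>n_i .$$
Every $t\in T$ satisfies $0\le t-t_0\le H$.

Let $W(t)=(t+1)\cdots(t+M)$. If $t\in T_i$, then $t\le n_i$ and $t+M\ge n_i-k+M\ge n_i'$. Each of the factors $n_i+1,\ldots,n_i'$ of $U_i$ therefore occurs among $t+1,\ldots,t+M$. So we may write
$$W(t)=U_i\,w_t\qquad(t\in T_i),$$
where $w_t$ is a product of at most $2k$ positive integers, none of which exceeds $2x+M\le 3x$. In particular
\begin{equation}\label{eq:w}
1\le w_t\le (3x)^{2k}.
\end{equation}

Consider the integer matrix with $3M$ columns and with rows indexed by $T$, in which the row of index $t\in T_i$ is
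$$\left(\ \Big(b_i\binom{t-t_0}{\alpha}\Big)_{0\le\alpha<2M}\ ,\ \ \Big(b_i'\,w_t\binom{t-t_0}{\beta}\Big)_{0\le\beta<M}\ \right).$$
A non-trivial linear relation between its columns would give real polynomials $V$ and $B$, not both zero, with $\deg V<2M$ and $\deg B<M$, such that $b_iV(t)=b_i'w_tB(t)$ for all $i$ and all $t\in T_i$. This equality can be written $V(t)=\rho_iW(t)B(t)$, so Lemma \ref{lemm:zero} rules it out. The matrix thus has rank $3M$. We choose $3M$ rows whose determinant $\Delta$ is not zero.

\medskip

We claim that $Q^M$ divides $\Delta$. For $0\le\beta<M$, the polynomial $W(t)\binom{t-t_0}{\beta}$ has degree less than $2M$ and takes integer values on $\bZ$. Hence there are integers $c_{\alpha\beta}$ such that
$$W(t)\binom{t-t_0}{\beta}=\sum_{0\le\alpha<2M}c_{\alpha\beta}\binom{t-t_0}{\alpha}.$$
From the column of index $\beta$ in the second group, subtract the combination with coefficients $c_{\alpha\beta}$ of the columns in the first group. This does not change $\Delta$. The new entry in the row of index $t\in T_i$ is
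$$\big(b_i'w_t-b_iW(t)\big)\binom{t-t_0}{\beta}=(b_i'-b_iU_i)\,w_t\binom{t-t_0}{\beta},$$
which is a multiple of $Q$ by \eqref{eq:cong}. The last $M$ columns are now divisible by $Q$, and the claim follows.

\medskip

It remains to bound $\Delta$, and for this we go back to the original entries. Put $Y=(eH/(2M))^{2M}$. By \eqref{eq:size}, \eqref{eq:binom} and \eqref{eq:w}, the entries have absolute value at most $(2x)^AY$ in the first $2M$ columns, and at most $(2x)^A(3x)^{2k}Y$ in the last $M$ columns. Therefore
$$Q^M\le|\Delta|\le (3M)^{3M}\big((2x)^AY\big)^{3M}(3x)^{2kM}.$$
Taking logarithms and dividing by $M$, we obtain
$$\log Q\le 3\log(3M)+3A\log(2x)+6M\log\frac{eH}{2M}+2k\log(3x).$$
Since $M\le x$, this proves the proposition.
\end{proof}

\section{On a dyadic interval}

We now show that a large set of indices contains either a very short block or a family of blocks to which Proposition \ref{prop:det} applies. In this section and the next one, we put $\lambda=\lfloor\log x\rfloor$.

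\begin{prop}\label{prop:common}
Let $\cN$ be a set of $j\ge1$ integers in $(x,2x]$, any two of which differ by more than $A$. Let $Q\ge1$ be an integer which divides $u_n$ for every $n\in\cN$.
\begin{enumerate}
\item We have $\log Q\le 6\,(x/j)\log x$.
\item If $\lambda^{10}\le j\le x/\lambda^3$, then $\log Q\le 155\,(x/j)\log\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $h=x/j$. The pairs of neighbouring elements of $\cN$ form $j-1$ blocks. Each has length greater than $A$, and the sum of the lengths is less than $x$.

For $j=1$, the first assertion follows from \eqref{eq:size}. For $j\ge2$, one of the blocks has length at most $x/(j-1)\le 2h$, and we apply Lemma \ref{lemm:oneblock}.

\medskip

Assume now that $\lambda^{10}\le j\le x/\lambda^3$, that is,
$$\lambda^3\le h\le x/\lambda^{10}.$$
If one of the blocks has length less than $h/\lambda$, then Lemma \ref{lemm:oneblock} gives $\log Q\le 4h$, which is enough. We may therefore suppose that no block is so short. Fewer than $j/4$ blocks have length greater than $4h$. So at least $j/2$ blocks have their length in $[h/\lambda,4h]$.

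Since $(1+1/\lambda)^{\lambda^2}\ge 2^\lambda\ge 4\lambda$, the interval $[h/\lambda,4h]$ is covered by $\lambda^2$ intervals of the form $[y,(1+1/\lambda)y]$. The interval $(x,2x]$ is covered by at most $2j/\lambda^4$ intervals of length $\lambda^4h$. By the pigeonhole principle, at least $\lambda^2/4$ blocks have their lengths in one interval of the first covering and their left endpoints in one interval of the second. We keep $r=7\lambda$ of them and list them in increasing order as $(n_1,n_1'),\ldots,(n_r,n_r')$. Then $n_i'\le n_{i+1}$ for $i<r$.

Let $G$ be the least of their lengths, and put
$$k=\lceil G/\lambda\rceil,\qquad M=G+2k,\qquad H=\lfloor 2\lambda^4h\rfloor .$$
We have $\lambda^2\le h/\lambda\le G\le 4h$. It follows that $k\le 2G/\lambda$ and $G\le M\le\frac76G$. In particular
\begin{equation}\label{eq:M}
\lambda^2\le h/\lambda\le M\le 5h,\qquad k\le 2M/\lambda,\qquad rk\ge 7G\ge 6M ,
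\end{equation}
and the conditions \eqref{eq:param} hold. The lengths of the $r$ blocks lie between $G=M-2k$ and $G+k=M-k$. The integer $n_r'-n_1+k$ is at most $\lambda^4h+4h+k\le 2\lambda^4h$, hence at most $H$.

Only \eqref{eq:separation} is left to check. By \eqref{eq:M},
\begin{equation}\label{eq:small}
(2k+3A+3)\log(3x)\le\Big(\frac{4M}{\lambda}+3A+3\Big)(\lambda+3)\le 5M .
\end{equation}
We also have $H/M\le 2\lambda^5$, so that $30H^2/M\le 120\lambda^9h\le 120x/\lambda$. The left-hand side of \eqref{eq:separation} is thus at most $(120e^5x/\lambda)^M$. This is less than $x^M$ because $x$ is large.

Proposition \ref{prop:det}, \eqref{eq:M} and \eqref{eq:small} now give
$$\log Q\le 6M\log(e\lambda^5)+5M\le 31M\log\lambda\le 155\,h\log\lambda.\qedhere$$
\end{proof}

\section{The method of Erd\H{o}s, Stewart, Luca and Shparlinski}

To pass from common divisors to sums of valuations, we arrange the terms by decreasing valuation. This way of counting comes from the earlier work on the problem (\cite{ES}, \cite{LS}; see also \cite{St04} and \cite{Lai}).

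\begin{proof}[Proof of Theorem \ref{theo:valuations}]
Fix a prime $p$ and a residue class modulo $A+1$. The class contains $J\le x$ integers of $(x,2x]$. Let $e_1\ge e_2\ge\cdots\ge e_J$ be the values of $v_p(u_n)$ at these integers. For each $j\le J$, the number $Q=p^{e_j}$ divides $u_n$ for at least $j$ integers $n$ of the class, and any two of these differ by more than $A$.

We apply the second part of Proposition \ref{prop:common} when $\lambda^{10}\le j\le x/\lambda^3$, and the first part for the other values of $j$. The sum of $1/j$ is at most $1+10\log\lambda$ over $j<\lambda^{10}$, at most $\log x$ over $\lambda^{10}\le j\le x/\lambda^3$, and at most $1+3\log\lambda$ over $x/\lambda^3<j\le x$. Hence
\begin{align*}
\sum_{j=1}^{J}e_j\log p&\le 6(2+13\log\lambda)\,x\log x+155\,x\log x\,\log\lambda\\
&\le 240\,x\log x\,\log\log x .
\end{align*}
None of the lower bounds required of $x$ depends on $p$. Adding the contributions of the $A+1$ residue classes, we obtain the theorem.
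\end{proof}

\section{Proof of Theorem \ref{theo:main}}

We first treat an arbitrary set of primes.

\begin{prop}\label{prop:units}
Let $S$ be a finite set of primes, which may depend on $x$. The number of integers $n\in(x,2x]$ such that all the prime factors of $u_n$ belong to $S$ is at most $480(A+1)\,|S|\log\log x$.
\end{prop}

\begin{proof}
Let $Z$ be the set of these integers. By \eqref{eq:size} and Theorem \ref{theo:valuations},
\begin{align*}
\tfrac12\,|Z|\,x\log x\le\sum_{n\in Z}\log u_n&\le\sum_{p\in S}\ \sum_{x<n\le2x}v_p(u_n)\log p\\
&\le 240(A+1)\,|S|\,x\log x\,\log\log x .\qedhere
\end{align*}
\end{proof}

\begin{rema}
Take for $S$ the set of all prime factors of $\prod_{x<n\le 2x}(n!+a_n)$. The proposition shows that this product has at least $(x-1)/(480(A+1)\log\log x)$ distinct prime factors.
\end{rema}

The main theorem follows by taking all the primes up to a given bound.

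\begin{proof}[Proof of Theorem \ref{theo:main}]
Fix $c>0$, and let $E_c$ be the set of integers $n\ge3$ such that $P(u_n)\le c\,n\log n/\log\log n$. Suppose that $x$ is also large in terms of $c$, and put
$$y=3c\,\frac{x\log x}{\log\log x}.$$
Every $n\in E_c\cap(x,2x]$ satisfies $P(u_n)\le y$. Since $y\ge x$, we have
$$\pi(y)\le\frac{2y}{\log x}=\frac{6c\,x}{\log\log x}.$$
Proposition \ref{prop:units}, applied to the set of primes $\le y$, gives
$$|E_c\cap(x,2x]|\le 2880(A+1)c\,x .$$
Now let $X$ be large. We add these inequalities for $x=X/2,X/4,\ldots$, stopping when $x$ falls below the fixed bound from which they are valid. This gives
$$|E_c\cap[1,X]|\le 2880(A+1)c\,X+O(1),$$
where the implied constant does not depend on $X$. The first assertion is proved.

If $\psi(n)\to+\infty$, then for every $c>0$ all but finitely many of the integers $n$ with $P(u_n)\le n\log n/(\psi(n)\log\log n)$ belong to $E_c$. These integers therefore form a set of density zero. The last assertion is obtained with $a_n=1$ and $\psi(n)=\log\log n$.
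\end{proof}

\begin{thebibliography}{10}

\bibitem{ES}
P.~Erd\H{o}s and C.~L. Stewart, \emph{On the greatest and least prime factors of $n!+1$}, J. London Math. Soc. (2) \textbf{13} (1976), 513--519.

\bibitem{Fe}
N.~I. Feldman, \emph{Improved estimate for a linear form of the logarithms of algebraic numbers}, Mat. Sb. \textbf{77} (1968), 423--436.

\bibitem{Ha}
D.~Hanson, \emph{On the product of the primes}, Canad. Math. Bull. \textbf{15} (1972), 33--37.

\bibitem{Lai}
L.~Lai, \emph{On the largest prime divisor of $n!+1$}, arXiv:2103.14894.

\bibitem{La}
M.~Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. \textbf{66} (1994), 181--199.

\bibitem{LS}
F.~Luca and I.~E. Shparlinski, \emph{Prime divisors of shifted factorials}, Bull. London Math. Soc. \textbf{37} (2005), 809--817.

\bibitem{MW}
M.~R. Murty and S.~Wong, \emph{The $ABC$ conjecture and prime divisors of the Lucas and Lehmer sequences}, in Number theory for the millennium III, A K Peters, Natick, MA, 2002, 43--54.

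\bibitem{St04}
C.~L. Stewart, \emph{On the greatest and least prime factors of $n!+1$, II}, Publ. Math. Debrecen \textbf{65} (2004), 461--480.

\bibitem{St13}
C.~L. Stewart, \emph{On divisors of Lucas and Lehmer numbers}, Acta Math. \textbf{211} (2013), 291--314.

\bibitem{Pre}
\emph{The largest prime factor of $a^n-b^n$ exceeds $n^{3/2-\varepsilon}$ for almost all $n$}, preprint (2026), arXiv:2612.21348.

\end{thebibliography}

\end{document}
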